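\documentclass[leqno]{article}
\usepackage[hmargin=30mm,vmargin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{cor}[Thm]{Corollary}

\begin{document}
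\title{Simple central zeros for sextic twists of elliptic curves over $\QQ[\sqrt{-3}]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that infinitely many sextic twists $y^2=x^3+d$ over $\QQ[\sqrt{-3}]$ have analytic rank exactly $2$, have a point of infinite order, and are not isogenous to their Galois conjugates. Consequently infinitely many newforms of weight $2$ have an $L$-function which is not self-dual and has a simple zero at the center. These zeros are not forced by a root number. The results are unconditional. They come from a first moment of central derivatives over the thin family of twists with a marked point. The critical range of this moment is controlled by an $L^{5/2}$ bound for the cubic theta function which is uniform in the level.
\end{abstract}

\section{Introduction}

Let $K=\QQ[\sqrt{-3}]$. The subject of this paper is the family of elliptic curves
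\begin{equation}\label{main}
E_t: y^2=x^3+t^2(1-t), \qquad t\in K\setminus\{0,1\}.
\end{equation}
These are the sextic twists $y^2=x^3+16D^2\alpha^3$ of Rosu \cite{Ro}, with $\alpha=1-t$ and with $D=t/(4-4t)$ now allowed to lie in $K$. Each $E_t$ contains the point $(t,t)$. Conversely, every sextic twist of positive rank occurs in \eqref{main}: take $t=x^3/y^2$ for a point $(x,y)$ of infinite order. Complex multiplication gives a unitary Hecke character $\psi_t$ of $K$ with
\[
L(E_t/K,s+\tfrac12)=L(s,\psi_t)L(s,\overline{\psi}_t).
\]

Sextic twists with nonzero central value are well understood. Rosu \cite{Ro} expressed such values through squares of traces of CM values, and the full Birch and Swinnerton-Dyer (BSD) conjecture in this case is a theorem of Burungale and Flach \cite{BF}. For a twist with a point of infinite order the central value is zero by Coates and Wiles \cite{CW}, and the question becomes the order of this zero.

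If the twist is defined over $\QQ$, then $L(s,\psi_t)$ is self-dual. Its sign can force a zero, and the Gross--Zagier formula \cite{GZ} can show that the zero is simple, as in the proof of Sylvester's conjecture \cite{BT}. For a general twist over $K$ neither tool is available. Rational points produce infinitely many central zeros of non-self-dual $L$-functions (see also \cite{FKK}), but to our knowledge the exact order had not been determined along any infinite family of them. There is a parallel difficulty for even signs over $\QQ$. Zywina \cite{Zy} found infinitely many curves of rank $2$, while on the analytic side Naccarato \cite{Na} obtains infinitely many of analytic rank $2$ or $4$, assuming the Riemann hypothesis for their $L$-functions.

\bigskip

Here are our results. Write $t=x/(x+z)$ with $x,z\in\OO_K$ coprime, and put $H(t)=\Nm x+\Nm z$. There are $\asymp A^2$ parameters with $H(t)\le A$.

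\begin{Thm}\label{thm1}
Let $\mathcal T$ be the set of $t\in K\setminus\{0,1\}$ such that:
\begin{itemize}
\item $E_t$ is not isogenous over $K$ to its conjugate $E_{\overline t}$, or equivalently $L(s,\psi_t)\neq L(s,\overline\psi_t)$,
\item the point $(t,t)$ has infinite order,
\item $L(s,\psi_t)$ has a simple zero at $s=1/2$, so that $\operatorname{ord}_{s=1}L(E_t/K,s)=2$.
\end{itemize}
Then $\sum_{t\in\mathcal T}H(t)^{-5/4+\epsilon}$ diverges for every $\epsilon>0$, and the curves $E_t$ with $t\in\mathcal T$ lie in infinitely many $K$-isomorphism classes.
\end{Thm}

The theta series of $\psi_t$ is a newform of weight $2$. For $t\in\mathcal T$, the Weil restriction of $E_t$ has endomorphism algebra $K$ over $\QQ$. Thus we get:

\begin{cor}
There are infinitely many newforms $f$ of weight $2$ with $f\ne\overline f$, $L(f,1)=0$ and $L'(f,1)\ne0$. There are infinitely many $\QQ$-simple abelian surfaces over $\QQ$ with multiplication by $K$, analytic rank exactly $2$ and Mordell--Weil rank at least $2$.
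\end{cor}

For these curves we obtain one of the two inequalities in the BSD rank conjecture. We do not prove the upper bound $\operatorname{rank}E_t(K)\le2$, and we make no claim about analytic rank $2$ for elliptic curves over $\QQ$.

Theorem \ref{thm1} is a consequence of the following first moment. Throughout, $\kappa=10^{-6}$.

\begin{Thm}\label{thm2}
For the weights $\omega_A(t)$ defined in \eqref{weights}, there is a constant $c\neq0$ such that
\[
\sum_{t\in K\setminus\{0,1\}}\omega_A(t)L'(\tfrac12,\psi_t)=(c+o(1))A^2,\qquad A\to\infty.
\]
The weights satisfy $\omega_A(t)\ll_{a,\epsilon}H(t)^{\epsilon}(A/H(t))^a$ for all $a\ge2-\kappa$ and $\epsilon>0$.
\end{Thm}

Moments of derivatives over nonlinear families were computed by Munshi \cite{Mu} and by Huang and Wei \cite{HW}, for zeros forced by the sign. In our case the family has size $A^2$ and the conductors have norm up to about $A^3$. Poisson summation in $t$ deals with ideals of norm below $A^2$. The functional equation and the large sieve deal with ideals of norm above $A^2$. At norm $\asymp A^2$ both methods give an error as large as the main term. The next theorem supplies the missing saving. Here $G(x)$ is the normalized cubic Gauss sum and $\overline\chi_n$ is the sextic residue symbol (see Section \ref{hecke}).

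\begin{Thm}\label{thm3}
Fix a nonzero $x_1\in\OO_K$, a function $u\in C_c^\infty(\CC^\times)$ and $C_0\geq1$. Let $n$ run over the squarefree $n\equiv1\,(3)$ prime to $6x_1$ with $A/C_0\le\Nm n\le C_0A$. Then
\[
\sum_n\Big|\sum_{x\equiv1(3)}\ \sum_{\Nm z\le C_0A}G(x)\,u\Big(\frac x{\sqrt A}\Big)e(x\theta)\,\beta(z)\,\overline\chi_n\big(x^2z(x_1x+z)^3\big)\Big|=o(A^{5/2}),
\]
uniformly in $\theta\in\CC$ and in $|\beta(z)|\le1$.
\end{Thm}

Completing the inner sums gives $O(A^{5/2})$. The improvement rests on the fact that the eigenvalue $8/9$ of the cubic theta function lies below the spectral gap $975/1024$ of congruence subgroups of $\SL_2(\OO_K)$.

\bigskip

Section \ref{background} collects what we need about Hecke characters, Eisenstein series and the cubic theta function. In Section \ref{moment} we build a double Dirichlet series and deduce Theorems \ref{thm1} and \ref{thm2} from Proposition \ref{key}. That proposition is reduced to Theorem \ref{thm3} in Section \ref{dual}, and Theorem \ref{thm3} is proved in Section \ref{bilinear}. Two local computations are left for the Appendix.

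Several ideas are borrowed. Correcting Euler factors to gain a functional equation is the method of multiple Dirichlet series \cite{FHL}, and our corrections at square factors are modeled on \cite{Za} and \cite{CG}. Passing to a smaller copy of the same sum goes back to Heath-Brown \cite{HB}, and the need to lose no logarithms near a self-dual range is familiar from Li \cite{Li}. In Section \ref{bilinear} we extract small prime factors in the manner of K\'atai \cite{Ka}.

\section{Background}\label{background}

Write $\OO=\OO_K$, $e(z)=e^{2\pi i(z+\overline z)}$, and $q=\Nm\pp$ for a prime $\pp$. An element is primary if it is $\equiv1\,(3)$. From now on $x,y,z$ denote coordinates of the parameter:
\[
y=x+z,\qquad t=x/y,\qquad d=x^2y^3z=y^6t^2(1-t).
\]
The letter $C$ denotes constants which may change from line to line.

For $f\in\ell^2(\OO)$ let $\widehat f(\theta)=\sum_xf(x)e(x\theta)$. This is a function on the torus $\CC/\frac1{\sqrt{-3}}\OO$, to which we give measure $1$. If $m(x)=\int e(x\theta)\,d\mu(\theta)$, we call the total mass of $\mu$ the \emph{Wiener norm} of $m$. It bounds the operator $\widehat f\mapsto\widehat{mf}$ on every $L^p$. The indicator of an ideal has Wiener norm $1$. For $u\in C_c^\infty(\CC)$, the Wiener norm of $u(x/\sqrt A)$ is bounded independently of $A$.

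\subsection{Hecke characters}\label{hecke}

For $\pp\nmid6$ let $\chi_\pp=\overline{\left(\frac{\cdot}{\pp}\right)}_6$, extended multiplicatively in the modulus. For $a\in K^\times$ let $\eta_a$ be the Hecke character with $\eta_a(\pp)=\chi_\pp(a)$ for $\pp\nmid 6a$. Its local components $\langle a,b\rangle_v=\eta_{a,v}(b)$ are sextic Hilbert symbols. They are bimultiplicative and skew-symmetric, and they satisfy $\langle a,-a\rangle_v=1$ and the product formula.

The unitary Hecke character $\psi$ of $y^2=x^3+1$ is unramified outside $6$, and
\begin{equation}\label{jacobi}
\psi(\pp)\chi_\pp(a)=-q^{-1/2}\sum_{u\in\FF_q}\chi_\pp^{-2}(u)\chi_\pp^3(u+a),\qquad a\in\FF_q
\end{equation}
(see \cite{IR}, Chapter 18). We have $\psi_t=\psi\eta_d$, whose conductor has norm $\ll H(t)^3$.

For $\pp\nmid6$ let $\eps_\pp(\eta)$ be the local root number for the standard additive character \cite{Ta}. It equals $1$ for unramified $\eta$. If $\eta$ is tamely ramified and $\eta'$ is unramified, then $\eps_\pp(\eta\eta')=\eta'(\pp)\eps_\pp(\eta)$. If $\eta$ is quadratic, then $\eps_\pp(\eta)^2=\eta_\pp(-1)$ and the global root number is $1$. For primary $c$ put
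\[
G(c)=\frac1{|c|}\sum_{u\bmod c}\overline{\left(\frac uc\right)}_3e\left(\frac uc\right).
\]
This has modulus $1$ for squarefree $c$ and vanishes otherwise. For primary $x$, and squarefree primary $c$ prime to $6$, we have
\begin{equation}\label{gauss}
\prod_{\pp|c}\eps_\pp(\eta_c^2)=G(c),\qquad G(cx)=G(c)G(x)\overline\chi_c^{\,2}(x).
\end{equation}

The marked point shows up in the following average.

\begin{Lem}\label{mean}
$\sum_{t\in\FF_q}\psi(\pp)\chi_\pp(t^2(1-t))=-\sqrt q$.
\end{Lem}

{\bf Proof:} For $t\ne0$, use \eqref{jacobi} and replace $u$ by $t^3u$. The summand becomes $\chi_\pp^{-2}(u)\chi_\pp^3(1+t(u-1))$. The last factor sums over $t\neq0$ to $q\one_{u=1}-1$. \qed

\begin{Lem}\label{thin}
\begin{enumerate}[(i)]
\item For all but finitely many $t$, the point $(t,t)$ has infinite order and $L(\frac12,\psi_t)=0$.
\item $E_t$ is $K$-isogenous to $E_{\overline t}$ if and only if $L(s,\psi_t)=L(s,\overline\psi_t)$. This holds for $O(B^{1+\epsilon})$ values of $t$ with $H(t)\le B$.
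\item A fixed curve is $K$-isomorphic to $E_t$ for $O(B^\epsilon)$ values of $t$ with $H(t)\le B$.
\end{enumerate}
\end{Lem}

{\bf Proof:} (i) The point $(t,t)$ gives a point of degree at most $6$ over $K$ on the untwisted curve, and this point determines $t$. There are finitely many torsion points of bounded degree. A point of infinite order forces $L(\frac12,\psi_t)=0$ by \cite{CW}.

(ii) Comparing infinity types, both conditions are equivalent to $\psi_t=\psi_{\overline t}$. This implies $v_\pp(d)\equiv v_{\overline\pp}(d)\ (6)$ for all $\pp$. Now $x,y,z$ are pairwise coprime and $d=x^2y^3z$. So no rational prime $p>3$ divides $\Nm z$ exactly once, and no $p\nmid6\Nm z$ divides $\Nm x$ exactly once. This leaves $O(B^{1/2+\epsilon})$ choices of $z$, and then $O(B^{1/2+\epsilon})$ choices of $x$.

(iii) Each such $t$ comes from a $K$-point of canonical height $O(\log B)$ on the fixed curve. \qed

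\subsection{Eisenstein series}

For an $\OO$-submodule $\Lambda\subset\OO^2$ of finite index $\Nm\Lambda$, let
\[
\mathcal E_\Lambda(w)=\Big(\frac{\sqrt3}{2\pi}\Big)^w\Gamma(w)\sum_{0\ne\vv\in\Lambda}|\vv|^{-2w}.
\]
By Poisson summation this is meromorphic, with simple poles at $w=0,2$ only, and its residue at $2$ is $1/\Nm\Lambda$. The determinant pairing shows that the dual lattice of $\Lambda$ is similar to $\Lambda$. Therefore
\begin{equation}\label{epstein}
\mathcal E_\Lambda(w)=(\Nm\Lambda)^{1-w}\mathcal E_\Lambda(2-w).
\end{equation}
Away from the poles, $\mathcal E_\Lambda(w)\ll(\Nm\Lambda)^2$ for $-1\le\re w\le3$.

\subsection{Properties of $\Theta$}\label{theta}

We use the cubic theta function of Kubota and Patterson (\cite{Pa}; see also \cite{DR}). It is a function on hyperbolic $3$-space $\mathbb H^3=\{(\zeta,v):\zeta\in\CC,\,v>0\}$ with Laplace eigenvalue $8/9$. It transforms under $\Gamma(3)\subset\SL_2(\OO)$ by the Kubota character, which sends $\left(\begin{smallmatrix}a&*\\c&*\end{smallmatrix}\right)$ to $\left(\frac ca\right)_3$, or to $1$ if $c=0$. At every cusp, it and its gradient grow at most like the $2/3$ power of the height. Suitably normalized,
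\[
\Theta(\zeta,v)=\tau_0v^{2/3}+\sum_{0\ne m\in\OO}\tau(m)\,vK_{1/3}\big(4\pi3^{-3/2}|m|v\big)\,e\big(m\zeta/\sqrt{-3}^{\,3}\big).
\]
For primary $m$ we have $\tau(m)=\sum_{cb^3=m}G(c)|b|$, summed over primary $b,c$. For all $m$ we have $|\tau(m)|^2\ll\Nm b$, where $b^3$ is the largest cube dividing $m$.

\begin{Lem}\label{sup}
Let $u$ be smooth and supported in a fixed annulus. Then
\[
\sum_{x\equiv1(3)}G(x)u(x/\sqrt A)e(x\theta)\ll A^{5/6}
\]
uniformly in $\theta$, with a constant bounded by a fixed $C^k$-norm of $u$.
\end{Lem}

{\bf Proof:} We may assume $A\gg1$. For $v=A^{-1/2}$, every $\SL_2(\OO)$-translate of $(\zeta,v)$ has height $\ll1/v$, so $\Theta(\zeta,v)\ll v^{-2/3}$. Multiply the coefficients by $\one_{x\equiv1(3)}u(x/\sqrt A)/K_{1/3}(4\pi3^{-3/2}|x|v)$, which has bounded Wiener norm. This gives the bound $v^{-5/3}=A^{5/6}$ with $\tau$ in place of $G$. Finally $G(x)=\sum_{b^3|x}\mu(b)|b|\tau(x/b^3)$, and $\sum_b|b|(\Nm b)^{-5/2}$ converges. \qed

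\bigskip

The next lemma is one step of Moser iteration, with the spectral gap in place of a Sobolev inequality.

\begin{Lem}\label{moser}
Let $\Gamma\subset\SL_2(\OO)$ be a congruence subgroup. Let $F$ have eigenvalue $8/9$, transform under $\Gamma$ by a unitary character, and satisfy the same growth conditions as $\Theta$. Then $\|F\|_{5/2}\ll\|F\|_2$ for the invariant probability measure on $\Gamma\backslash\mathbb H^3$, with an absolute constant.
\end{Lem}

{\bf Proof:} Integrate the eigenvalue equation against $|F|^{1/2}\overline F$. The boundary terms at height $v$ are $O(v^{5/3-2})$ and disappear in the limit. Put $f=|F|^{5/4}$. As $|\nabla F|\ge|\nabla|F||$, we get
\[
\frac89\int f^2\ge\frac32\int|F|^{1/2}\big|\nabla|F|\big|^2=\frac{24}{25}\int|\nabla f|^2.
\]
The bound $7/64$ towards the Ramanujan conjecture (\cite{BB}, Theorem 1), taken at the complex place, says that the nonzero spectrum of $\Gamma\backslash\mathbb H^3$ is at least $1-(7/32)^2=975/1024$. Hence
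\[
\frac{975}{1024}\Big(\int f^2-\Big(\int f\Big)^2\Big)\le\int|\nabla f|^2\le\frac{25}{27}\int f^2.
\]
Since $25/27<975/1024$, we obtain $\int f^2\ll(\int f)^2\le\|F\|_2^{5/2}$. \qed

\bigskip

Consider a family of functions $f\in\ell^2(\OO)$, each given with a scale $A\ge1$. We call it \emph{flat} if for every $\epsilon>0$ there is $J$ such that every member can be written as
\begin{equation}\label{flat}
f=f^{(1)}+f^{(2)},\qquad\|\widehat{f^{(1)}}\|_\infty\le J\sqrt A,\qquad\|f^{(2)}\|_2\le\epsilon\sqrt A.
\end{equation}
Let $\NN(R)$ be the set of squarefree primary $n$ prime to $6$ with $\sum_{\pp|n}q^{-1/2}\le R$.

\begin{Lem}\label{flatlem}
Fix $R\geq1$ and $u\in C_c^\infty(\CC^\times)$. The functions
\[
x\mapsto\one_{x\equiv1(3)}\,G(x)\overline\chi_n^{\,2}(x)\,u(x/\sqrt A)\,e(x\theta),\qquad n\in\NN(R),\ \Nm n\le RA,\ \theta\in\CC,
\]
form a flat family.
\end{Lem}

{\bf Proof:} Constants may depend on $R$ and $u$. Let $\delta_j=\left(\begin{smallmatrix}1&3j\\0&n\end{smallmatrix}\right)$ and $\Theta_n=|n|^{-1}\sum_{j\bmod n}\Theta\circ\delta_j$. The nonconstant Fourier coefficients of $\Theta_n$ are $\tau(nx)$.

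Let $\Gamma=\Gamma(3)\cap\Gamma_0(n)$, and let $\gamma\in\Gamma$ have first column $(a,c)$. Then $\delta_j\gamma=\gamma_j\delta_{j'}$, where $j\mapsto j'$ is a permutation and $\gamma_j\in\Gamma(3)$ has first column $(a+3jc,nc)$. By cubic reciprocity, the Kubota symbol of $\gamma_j$ is that of $\gamma$ times $\left(\frac an\right)_3$, for every $j$. So Lemma \ref{moser} applies to $\Theta_n$.

For all $B>0$ we have
\begin{equation}\label{meansq}
\sum_{0<\Nm x\le B}|\tau(nx)|^2\ll B\sum_b\frac{\Nm\gcd(b,n)}{(\Nm b)^2}\ll B.
\end{equation}
By Parseval, the mean of $|\Theta_n(\cdot,v)|^2$ has upper limit $O(1)$ as $v\to0$. For fixed $n$, these closed horospheres equidistribute in $\Gamma\backslash\mathbb H^3$ \cite{EM}. Applying this to compactly supported minorants of $|\Theta_n|^2$ gives $\|\Theta_n\|_2\ll1$. Hence $\|\Theta_n\|_{5/2}\ll1$.

The slab $\{\zeta\in\CC/3\OO,\ 1\le v\sqrt A\le2\}$ has volume $\asymp A$. An element of $\Gamma$ which takes a point of the slab back into the slab has bottom row $(c,c')$ with $n|c$ and $|c\zeta+c'|^2+|c|^2v^2\le2$. So the slab maps to $\Gamma\backslash\mathbb H^3$ with multiplicity $\ll A/\Nm n$, and the target has volume $\ll\Nm n$. Thus for some $v\asymp A^{-1/2}$ the mean of $|\Theta_n(\cdot,v)|^{5/2}$ is $O(1)$.

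Fix $Y$, and let $m(x)$ be the indicator of the primary $x$ such that $\pp^3\nmid nx$ whenever $q\le Y$. Its Wiener norm is $O_Y(1)$. As in Lemma \ref{sup}, the Fourier transform of $\tau(nx)m(x)u(x/\sqrt A)e(x\theta)$ has $L^{5/2}$-norm $\ll_Y\sqrt A$. Truncating the transform at height $J\sqrt A$ shows that these functions form a flat family. The difference $\tau(nx)m(x)-G(nx)$ on primary $x$ involves only the terms $\Nm b>Y$ of \eqref{meansq}, and these total $\ll BY^{-1/2}$. We take $Y$ large and use \eqref{gauss}. \qed

\section{Computing the first moment}\label{moment}

Let $S$ consist of the infinite place and the primes of norm at most a large constant $q_0$, with $q_0^{2\kappa}\ge2$. Unless stated otherwise, primes $\pp$ lie outside $S$. For $s,w\in\CC$ we write $\sigma=\re s$ and $\delta=\re(w+2s)$, and we work in the region
\[
\RR:\qquad-\tfrac54\le\sigma\le10,\qquad2-\kappa\le\re w\le100,\qquad\delta\ge2-\kappa.
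\]
In this section and the next, implied constants in global estimates may grow polynomially in $|s|+|w|$.

\subsection{Local weights}

Fix a uniformizer $\pi$ at $\pp$ and put
\[
X=\psi(\pp)q^{-1/2-s},\quad X'=q^{1-w}X,\quad X^*=\frac1{qX},\quad U=qX^2,\quad\rho=XX',\quad\nu=\zeta_\pp\sqrt q\,\rho,
\]
where $\zeta_\pp=\eps_\pp(\eta_\pi)\eps_\pp(\eta_\pi^2)\eps_\pp(\eta_\pi^3)\langle\pi,\pi\rangle_\pp$ has modulus $1$. The involution $(s,w)\mapsto(s+w-1,2-w)$ interchanges $X$ and $X'$. On $\RR$ we have
\[
|X'|\le q^{-3/2+\kappa},\qquad|\rho|\le q^{-2+\kappa},\qquad|\nu X|=q^{-\delta-\sigma}\le q^{-3/4+\kappa}.
\]

Let $t\in\PP^1(K)$ have primitive vector $\vv=(x,z)$. When $\eta_d$ is unramified at $\pp$ we write $\lambda=\eta_d(\pp)$, so that $L_\pp(\frac12+s,\psi_t)=(1-\lambda X)^{-1}$. For a lattice $\Lambda\subset\OO_\pp^2$ of index $q^j$, let
\[
e_\Lambda(t)=X^jq^{-iw},\qquad\text{where $i\ge0$ is minimal with }\pi^i\vv\in\Lambda.
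\]
Let
\[
g(t)=\frac{\lambda(1+\nu\lambda)}{(1-\lambda X)(1-\lambda X')}\quad\text{if }\pp\nmid xyz,\qquad g(t)=0\quad\text{otherwise}.
\]
If $r=v_\pp(y)\geq1$, put $k=\lfloor r/2\rfloor$, and put $\gamma_r=1$ for odd $r$ and $\gamma_r=(1-\lambda X)/(1-\lambda X^*)$ for even $r$. The following lemma is proved in the Appendix.

\begin{Lem}\label{local1}
There are symmetric rational functions $c_\Lambda(X,X')$ with the following properties. For $|X|,|X'|\le1/q$ we have $c_{\OO_\pp^2}=1+O(|\rho|)$ and $c_\Lambda\ll(\Nm\Lambda)^{1/2}$. For $\sigma\ge8$ and $\re w\ge3$, the sum $h_\pp(t)=\sum_\Lambda c_\Lambda e_\Lambda(t)$ equals
\[
h_\pp(t)=\begin{cases}b_1+(X-X'/q)g(t)&\text{if }\pp\nmid y,\\ b_2+b_3(U^k/\gamma_r-1)&\text{if }\pp|y,\ y\ne0,\\ b_2-b_3&\text{if }y=0.\end{cases}
\]
Here the $b_i$ do not depend on $t$, and on $\RR$ we have, with holomorphic error terms,
\[
b_1=1+O(|X'|),\quad b_2=1+\nu X+O(|X'|+|\rho|),\quad b_3=\big(1+\nu X+O(|X'|)\big)\frac{U-\rho}{U-1}.
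\]
For $w=2$ and $\sigma\ge-\kappa$, with $\Nm\Lambda=q^j$, we have $\sum_\Lambda c_\Lambda(X/q)^j=1-q^{-1-s}+O(q^{-5/4})$.
\end{Lem}

Put $P_\pp(t)=h_\pp(t)/L_\pp(\frac12+s,\psi_t)$. For even $r$ we have $X^*=X/U$, and so
\[
(1-\lambda X)(U^k/\gamma_r-1)=(U^k-1)-\lambda X(U^{k-1}-1),
\]
which is divisible by $U-1$. Thus $P_\pp(t)$ is holomorphic on $\RR$ in all cases. With $m=v_\pp(xyz)$, we get
\begin{equation}\label{P}
P_\pp(t)=1+\nu X\lambda^2+O(|\rho|+|X'|)\ \text{ if }m=0,\qquad P_\pp(t)\ll m\max(1,q^{-\sigma})^m\ \text{ if }m\ge1.
\end{equation}

\subsection{The double Dirichlet series}

For $\sigma\ge8$ and $\re w\ge3$ define
\[
Z(s,w)=\sum_{t\in\PP^1(K)}H(t)^{-w}\prod_\pp h_\pp(t),\qquad Z^*=\zeta^*(w)Z,\qquad\zeta^*(w)=6\Big(\frac{\sqrt3}{2\pi}\Big)^w\Gamma(w)\zeta_K(w).
\]

\begin{Lem}\label{FE}
For $\sigma=10$, the function $Z^*$ continues to $-1\le\re w\le3$, and it is bounded away from simple poles at $w=0,2$. On $\re w=-1$ we have $Z^*(s,w)=Z^*(s+w-1,2-w)$. The residue $\MM(s)$ at $w=2$ equals $\zeta_K(1+s)^{-1}$ times a function which is holomorphic, bounded and nonzero for $\sigma\ge-\kappa$.
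\end{Lem}

{\bf Proof:} Group the vectors of a lattice by the line they span. This gives
\[
Z^*(s,w)=\sum_\Lambda\Big(\prod_\pp c_{\Lambda_\pp}\Big)\psi(\det\Lambda)(\Nm\Lambda)^{-1/2-s}\,\mathcal E_\Lambda(w),
\]
summed over the $\Lambda\subset\OO^2$ with determinant prime to $S$. The series converges absolutely in the stated range. By \eqref{epstein} and the symmetry of $c_\Lambda$, each term satisfies the functional equation. The residue is the product of the local sums at the end of Lemma \ref{local1}, and $q_0$ is large. \qed

\bigskip

Write $Z=Z^\circ+Z^{\rm deg}$, where $Z^{\rm deg}$ consists of the terms $t=0,1,\infty$. Then
\[
Z^\circ(s,w)=\sum_{t\ne0,1,\infty}H(t)^{-w}L^S(\tfrac12+s,\psi_t)\prod_\pp P_\pp(t),
\]
and by \eqref{P} this converges absolutely on the part $\re w=100$ of $\RR$. For $\sigma\geq-\kappa$ in $\RR$, both $b_1$ and $(1-U)(b_2-b_3)$ are $1+O(q^{-5/4})$. Also $\prod_\pp(1-U)^{-1}=L^S(2s,\psi^2)$ is entire. So $Z^{\rm deg}$ is holomorphic and of polynomial growth on the part $\sigma\ge-\kappa$ of $\RR$.

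Let $\Omega(s,w)=we^{s^2+w^2}$, and for $A,M>0$ set
\[
Z_A(s)=\frac1{2\pi i}\int_{(100)}Z^*(s,w)\Omega(s,w)A^w\,dw,\qquad I(A,M)=\frac1{2\pi i}\int_{(10)}Z_A(s)M^s\,ds.
\]
Define $I^\flat$ in the same way with $\Omega(s+w-1,2-w)$ in place of $\Omega(s,w)$. In $I(A,M)$, move $w$ to $\re w=-1$ and use Lemma \ref{FE}. The pole at $w=0$ is cancelled by $\Omega$, and we get
\begin{equation}\label{reflect}
I(A,M)=A^2\mathfrak m(M)+\frac{A^2}MI^\flat\Big(\frac MA,M\Big),\qquad\mathfrak m(M)=\frac1{2\pi i}\int_{(0)}\MM(s)\Omega(s,2)M^s\,ds.
\end{equation}
All derivatives of $1/\zeta_K(1+s)$ have polynomial growth on $\sigma\ge0$, so $\mathfrak m$ is a Schwartz function of $\log M$.

The next proposition is proved in Section \ref{dual}.

\begin{Prop}\label{key}
For $A>0$ and $\Delta\ge1$ we have
\[
I(A,\Delta A^2)\ll A^2\Delta^{-1}+A^{2-\kappa}\Delta^{-\kappa}.
\]
For fixed $\Delta$ we have $I(A,\Delta A^2)=o(A^2)$ as $A\to\infty$. Both statements also hold for $I^\flat$.
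\end{Prop}

\subsection{Proofs of Theorems \ref{thm2} and \ref{thm1}}

The weights are
\begin{equation}\label{weights}
\omega_A(t)=\prod_{v\in S,\,v\nmid\infty}L_v(\tfrac12,\psi_t)^{-1}\cdot\frac1{2\pi i}\int_{(100)}\zeta^*(w)\Omega(0,w)\Big(\frac A{H(t)}\Big)^w\prod_\pp P_\pp(t)\big|_{s=0}\,dw.
\end{equation}
At $s=0$ the estimates \eqref{P} hold on all of $\re w\ge2-\kappa$, and they give $\prod_\pp P_\pp(t)\ll H(t)^\epsilon$. Moving the contour proves the bound for $\omega_A(t)$.

\bigskip

{\bf Proof of Theorem \ref{thm2}:} By Lemma \ref{thin}(i), almost all terms of $Z_A(s)$ vanish at $s=0$. In the finitely many others, including the degenerate ones, move $w$ to $\re w=2-\kappa$. This gives
\[
Z_A(0)\ll A^{2-\kappa},\qquad Z_A'(0)=\sum_t\omega_A(t)L'(\tfrac12,\psi_t)+O(A^{2-\kappa}).
\]
Since $Z_A$ is holomorphic and rapidly decreasing for $-\kappa\le\sigma\le10$, Mellin inversion gives
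\[
Z_A'(0)+2Z_A(0)\log A=\int_0^\infty I(A,M)\log\frac{A^2}M\,\frac{dM}M.
\]
Use \eqref{reflect} for $M<A^2$. The right side becomes
\[
A^2\int_0^{A^2}\mathfrak m(M)\log\frac{A^2}M\,\frac{dM}M+\int_1^\infty\Big(\Delta I^\flat\big(\tfrac A\Delta,\Delta(\tfrac A\Delta)^2\big)-I(A,\Delta A^2)\Big)\log\Delta\,\frac{d\Delta}\Delta.
\]
As $\MM(0)=0$, the first term is $(c+o(1))A^2$ with $c=\Omega(0,2)\MM'(0)\ne0$. By Proposition \ref{key}, the bracket in the second term is $\ll A^2\Delta^{-\kappa}$, and it is $o(A^2)$ for each $\Delta$. So the second term is $o(A^2)$ by dominated convergence. \qed

\bigskip

{\bf Proof of Theorem \ref{thm1}:} Suppose that the series converges for some $0<\epsilon<\kappa$. By Lemma \ref{thin}(i) and (ii), it still converges when taken over all $t$ with $L'(\frac12,\psi_t)\ne0$. The convexity bound is $L'(\frac12,\psi_t)\ll H(t)^{3/4+\epsilon/4}$. We also have $\omega_A(t)\ll H(t)^{\epsilon/4}(A/H(t))^{2-\epsilon/2}$. So the sum in Theorem \ref{thm2} is $O(A^{2-\epsilon/2})$, a contradiction. The last assertion follows from Lemma \ref{thin}(iii). \qed

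\section{The dual sum}\label{dual}

In this section we prove Proposition \ref{key}, assuming Theorem \ref{thm3}. About $\Omega$ we use only that it is entire with Gaussian decay, so the proof covers $I^\flat$ as well. We stay in the part $\sigma\le-\kappa$ of $\RR$. For $M=\Delta A^2$ we have $|M^sA^w|=\Delta^\sigma A^\delta$. Taking $\sigma=-\kappa$ and $\delta=2-\kappa$ shows that $Z^{\rm deg}$ contributes $O(A^{2-\kappa}\Delta^{-\kappa})$.

\subsection{Root numbers}

For $\vv=(x,z)\in\OO^2$ put $K_\pp(\vv)=\overline\chi_\pp(x^2y^3z)$. When $\pp\nmid xz$ this depends only on $x/z$ modulo $\pp$. Let $c_\pp$ be the mean of $(1-K_\pp X^*)^{-1}$ over $x/z\in\FF_q^\times$. Define $F_\pp$ by
\[
c_\pp(1+F_\pp)=(1-K_\pp X^*)^{-1}\ \text{ if }\pp\nmid xz,\qquad F_\pp=0\ \text{ if }\pp|xz.
\]
Then $F_\pp$ has mean zero and $F_\pp\ll q^{-1/2+\sigma}$. Jacobi sums have modulus at most $\sqrt q$, so $c_\pp=1+O(q^{-1+\sigma})$ and
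\begin{equation}\label{F}
F_\pp(\vv)=\sum_{\xi\ne1}a_\pp(\xi)\xi(x)\overline\xi(z),\qquad|a_\pp(\xi)|\le\frac{q^\sigma}{q-1}(1+Cq^\sigma),
\end{equation}
where $\xi$ runs over characters of $\FF_q^\times$. We extend $F_\pp$ and $K_\pp$ multiplicatively to squarefree moduli.

For $xyz\ne0$, with $\vv$ not necessarily primitive, define
\[
\WW_\pp(\vv)=\eps_\pp(\eta_x^2)\eps_\pp(\eta_y^3)\eps_\pp(\eta_z)\langle z,x^4y^3\rangle_\pp(\sqrt qX)^{v_\pp(xyz)},\qquad\WW(\vv)=\prod_{v\in S}\gamma_v(t)\prod_\pp\WW_\pp(\vv).
\]
Here $\gamma_v(t)=\eps_v(\frac12+s,\psi_t)L_v(\frac12-s,\overline\psi_t)/L_v(\frac12+s,\psi_t)$ is Tate's local factor. Let $\one_\pp$ be the indicator of the condition that $\pp^2\nmid x$ and $\pp^2\nmid z$. In the Appendix we derive the following from the functional equation of $L(s,\psi_t)$.

\begin{Lem}\label{local2}
For $\sigma=-5/4$ and $\re w=100$,
\begin{equation}\label{dualsum}
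Z^\circ(s,w)=\frac16\prod_\pp c_\pp\sum_\vv|\vv|^{-2w}\WW(\vv)\sum_\dd F_\dd(\vv)\prod_\pp(\one_\pp+R_\pp)(\vv).
\end{equation}
Here $\vv$ runs over the pairs with $xyz\ne0$ and no common factor in $S$, and $\dd$ over the squarefree ideals prime to $S$. The $R_\pp(\vv)$ are holomorphic on the part $\sigma\le-\kappa$ of $\RR$, and satisfy:
\begin{enumerate}[(i)]
\item On the set $v_\pp(xyz)=m$, the function $\one_\pp+R_\pp-1$ is periodic modulo $\pp^{m+1}$. It is $O(q^{-5/4})$ for $m=0$, $O(q^{-1})$ for $m=1$, and $O(1)$ for $m\ge2$.
\item If $\sigma\le-3/4$, then $R_\pp(\vv)=\sum_ja_j\alpha_j(x)\beta_j(z)$, where $\alpha_j,\beta_j$ are periodic, bounded by $1$, and supported on multiples of $\pp^{i_j},\pp^{i_j'}$ respectively, and $\sum_j|a_j|q^{-(i_j+i_j')/2}\ll q^{-5/4}$.
\end{enumerate}
\end{Lem}

The product $\prod_\pp c_\pp$ is holomorphic and bounded for $\sigma\le-\kappa$. In \eqref{dualsum} we insert a smooth dyadic partition of unity $V(|\vv|^2/B)$, with $B\ge1$. Let $N_0$ be the least power of $2$ with $N_0\ge B^{1/2+\kappa}$. We split the sum over $\dd$ into $\Nm\dd\le N_0$ and the ranges $N<\Nm\dd\le2N$, for powers of two $N\ge N_0$. Call the resulting pieces $Z_{B,0}$ and $Z_{B,N}$. Each piece is holomorphic for $\sigma\le-\kappa$, so we may choose the contours separately for each.

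\begin{Lem}\label{separate}
The function $V(|\vv|^2/B)|\vv|^{-2w}\WW(\vv)$, extended by zero to the $\vv$ omitted from \eqref{dualsum}, equals $B^{-w-3s}$ times an integral of products $\alpha(x)\beta(z)$. The measure has mass $O(1)$ and does not depend on $B$. The functions $\alpha,\beta$ are bounded and supported on nonzero elements of norm $\ll B$, and
\begin{equation}\label{alpha}
\alpha(x)=\prod_\pp\eps_\pp(\eta_x^2)\cdot\phi(x)\Big(\frac{|x|_S}B\Big)^{-s}u_0\Big(\frac x{\sqrt B}\Big)e\Big(x\theta_1+\frac{x\theta_2}{\sqrt B}\Big).
\end{equation}
Here $|x|_S=\prod_{v\in S}|x|_v$, the cutoff $u_0\in C_c^\infty(\CC)$ is fixed, and $\phi$ lies in a fixed finite set of unitary characters of $\prod_{v\in S}K_v^\times$. Moreover $\|\widehat\alpha\|_\infty\ll B^{19/20}$.
\end{Lem}

{\bf Proof:} The product formulas move $\prod_\pp\eps_\pp(\eta_y^3)\langle z,x^4y^3\rangle_\pp$ to the places of $S$. Together with $\prod_{v\in S}\gamma_v(t)$, it is therefore a function of the classes of $x,y,z$ in the finite group $\prod_{v\in S}K_v^\times/K_v^{\times6}$. We expand it in characters. For $a=x,y,z$ we also have
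\[
\prod_\pp(\sqrt qX)^{v_\pp(a)}=|a|_S^{-s}\prod_{v\in S}\psi_v(a)^{-1}.
\]

It remains to separate the factors $\phi_v(y)|y|_v^{-s}$ for $v\in S$. We decompose each of them according to the size of $|y|_v$. At a finite place every piece has Wiener norm $\ll|y|_v^{-\sigma}$. At infinity we rescale by $\sqrt B$ and include the factor $V(|\vv|^2)|\vv|^{-2w}$. Then the Fourier transform of a smooth dyadic piece satisfies the same bound in $L^1(\CC^2)$. These bounds are summable since $\sigma\le-\kappa$. Additive characters of $y=x+z$ separate, and the condition on common factors in $S$ is periodic. This proves the first part.

For the last bound write $x=x_1x'$, where $x'$ is the primary product of the primes outside $S$ that divide $x$ exactly once. There are $O(Y^{1/2})$ possible $x_1$ of norm at most $Y$. So the $x$ with $\Nm x_1>B^{1/10}$ contribute $O(B^{19/20})$. For fixed $x_1$, by \eqref{gauss}, the nonarchimedean part of \eqref{alpha} and the coprimality conditions give $G(x')$ times a bounded function of $x'$ whose period has norm $\ll\Nm x_1$. Lemma \ref{sup}, on dyadic ranges, bounds the sum over $x'$ by $O(\Nm x_1\,(B/\Nm x_1)^{5/6})$. These bounds add up to $O(B^{9/10})$. \qed

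\subsection{The large sieve}

For $\alpha,\beta$ supported on elements of norm $\ll B$, and for $N\ge1/2$, let
\[
\BB(N;\alpha,\beta)=\sum_{N<\Nm\dd\le2N}\Big|\sum_{x,z}\alpha(x)\beta(z)F_\dd(x,z)\Big|.
\]

\begin{Lem}\label{sieve}
\begin{enumerate}[(i)]
\item If $\sigma\le-3/4$ and $N\ge B^{1/2+\kappa}$, then $\BB\ll N^{\sigma+1}\|\alpha\|_2\|\beta\|_2$.
\item If $\alpha,\beta\ll1$, $\|\widehat\alpha\|_\infty\ll B^{19/20}$ and $N\le2B^{1/2+\kappa}$, then $\BB\ll N^\sigma B^{2-1/100}$.
\end{enumerate}
\end{Lem}

{\bf Proof:} The large sieve over $K$ \cite{Hu} states that
\[
\sum_{\Nm\dd\le N}\frac{\Nm\dd}{\varphi(\dd)}\sum_{\xi\bmod\dd\text{ primitive}}\Big|\sum_x\alpha(x)\xi(x)\Big|^2\ll(B+N^2)\|\alpha\|_2^2.
\]
By \eqref{F}, $F_\dd$ is a combination of the functions $\xi(x)\overline\xi(z)$ with $\xi$ primitive. The coefficients are $\ll N^\sigma\varphi(\dd)^{-1}\sum_{\ee|\dd}a(\ee)$, where $a(\ee)=\prod_{\pp|\ee}Cq^\sigma$.

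(i) The divisors with $\Nm\ee>N^{\kappa/2}$ contribute $O(1)$ to the last sum, so we may drop them. For each remaining $\ee$, fix the component of $\xi$ modulo $\ee$, and apply Cauchy--Schwarz and the large sieve to $\dd/\ee$. We get
\[
\BB\ll N^\sigma\|\alpha\|_2\|\beta\|_2\sum_{\Nm\ee\le N^{\kappa/2}}a(\ee)\Big(\frac{B\Nm\ee}N+\frac N{\Nm\ee}\Big).
\]
The sum is $\ll BN^{\kappa-1}+N\ll N$.

(ii) Here we use $\sum_{\ee|\dd}a(\ee)\ll N^\kappa$. The large sieve gives $\BB\ll N^{\sigma+\kappa}(B/N+N)B$, which suffices for $N\ge B^{1/50}$. For smaller $N$, note that $\xi$ has Wiener norm $\ll\sqrt N$. Hence $\BB\ll N^{\sigma+\kappa+3/2}B^{39/20}$, which again suffices. \qed

\subsection{The upper bound}

\begin{Lem}\label{small}
For $\sigma=-\kappa$ and $\delta=2-\kappa$ we have $Z_{B,0}\ll B^{-\kappa}$.
\end{Lem}

{\bf Proof:} Let $r_\pp$ be the restriction of $\one_\pp+R_\pp-1$ to $v_\pp(xyz)\le1$. For $m\ge2$ let $r_{\pp^m}$ be its restriction to $v_\pp(xyz)=m$. Extending multiplicatively, we have $\prod_\pp(\one_\pp+R_\pp)=\sum_\ee r_\ee$. Each $r_\ee$ is periodic modulo $\ee^2$ and is $O(\Nm\ee)$. Put $E=B^{1/2000}$, and leave aside the factor $B^{-w-3s}$ for the moment.

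For $\Nm\ee\le E$, expand $r_\ee$ in additive characters. By Lemmas \ref{separate} and \ref{sieve}(ii), these terms contribute $\ll E^6B^{2-1/100}$.

For the other terms, let $\mathfrak f$ be the powerful part of $xyz$. Rankin's trick and Lemma \ref{local2}(i) give
\[
\sum_{\Nm\ee>E}|r_\ee(\vv)|\ll B^\kappa\min\big(1,(\Nm\mathfrak f/E)^{1/8}\big).
\]
Suppose $\Nm\mathfrak f>E^{1/2}$. Then either $\gcd(x,z)$ or the powerful part of one of $x,y,z$ has norm above $E^{1/12}$. This happens for $O(B^2E^{-1/24})$ vectors. So the square of the displayed sum, added over $\vv$, is $\ll B^{2+2\kappa}E^{-1/24}$.

The functions $F_\dd$ are pairwise orthogonal over complete residue systems. Majorize the range of $\vv$ by a band-limited function on the scale $|\vv|^2\asymp N_0^2$, so that Poisson summation leaves only the zero frequency. Then
\[
\sum_{|\vv|^2\ll B}\Big|\sum_{\Nm\dd\le N_0}F_\dd(\vv)\Big|^2\ll N_0^4\prod_\pp(1+Cq^{-1-2\kappa})\ll B^{2+4\kappa}.
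\]
By Cauchy--Schwarz, the terms $\Nm\ee>E$ contribute $\ll B^{2+3\kappa}E^{-1/48}\ll B^{2-7\kappa}$. Finally $|B^{-w-3s}|=B^{-2+2\kappa}$. \qed

\bigskip

Thus the pieces $Z_{B,0}$ together contribute $O(A^{2-\kappa}\Delta^{-\kappa})$ to $I(A,\Delta A^2)$.

Now let $\sigma\le-3/4$, and expand $\prod_\pp(\one_\pp+R_\pp)$ by Lemma \ref{local2}(ii). Any product of the $\one_\pp$ is a function of $x$ times a function of $z$. Restricting $\alpha$ to multiples of $\ee$ leaves a norm $\ll(B/\Nm\ee)^{1/2}$, and likewise for $\beta$. Since $\prod_\pp(1+Cq^{-5/4})$ converges, Lemmas \ref{separate} and \ref{sieve}(i) give
\begin{equation}\label{block}
Z_{B,N}\ll B^{-\re w-3\sigma}N^{\sigma+1}B=B^{2-\delta}(N/B)^{\sigma+1}.
\end{equation}
Choose $\delta=2\pm\kappa$ and $\sigma=-1\pm\frac14$ with the best signs. The contribution of $Z_{B,N}$ to $I(A,\Delta A^2)$ is then
\begin{equation}\label{blocks}
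\ll\frac{A^2}\Delta\min\Big(\frac AB,\frac BA\Big)^\kappa\min\Big(\frac{\Delta N}B,\frac B{\Delta N}\Big)^{1/4}.
\end{equation}
Summing over $B$ and $N$ proves the first part of Proposition \ref{key}.

\subsection{The critical range}

Fix $\Delta$. By \eqref{blocks}, it is enough to treat the boundedly many pieces with $B\asymp N\asymp A$. We take $\sigma=-1$ and $\delta=2$. By \eqref{block} and dominated convergence, we need $Z_{B,N}=o(1)$ for fixed $s,w$.

The expansions used for \eqref{block} converge absolutely, uniformly in $B$. So we may treat one term of them, and it suffices to prove
\begin{equation}\label{goal}
\BB(N;\alpha,\beta)=o(B).
\end{equation}
Here $\beta$ is bounded. The function $\alpha$ is \eqref{alpha}, multiplied by a fixed periodic function and by the indicator that $x$ is squarefree outside a fixed finite set $S'\supset S$.

Write $x=x_1x'$, with $x_1$ composed of primes in $S'$, and $x'$ primary and prime to $S'$. Removing large $x_1$, and smoothly removing small $x/\sqrt B$, changes $\alpha$ by an arbitrarily small multiple of $\sqrt B$ in $\ell^2$. By Lemma \ref{sieve}(i) and \eqref{gauss}, we may therefore assume that $\alpha$ is supported on the elements $x_1x'$ with $x_1$ fixed and $x'$ primary, and that
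\begin{equation}\label{basic}
\alpha(x_1x')=G(x')u(x'/\sqrt B)e(x'\theta),
\end{equation}
with a fixed $u\in C_c^\infty(\CC^\times)$. Lemma \ref{sup} gives $\|\widehat\alpha\|_\infty\ll B^{5/6}$.

At $\sigma=-1$ we have $X^*K_\pp-F_\pp=(1-c_\pp^{-1})\one_{\pp\nmid xz}+O(q^{-3})$. This is a combination of additive characters of $x$, whose coefficients are functions of $z$ with sup norms adding up to $O(q^{-2})$. In \eqref{goal}, replace $F_\pp$ by $X^*K_\pp$ for all $\pp|\dd$ with $q>Y$. By both parts of Lemma \ref{sieve}, the error is
\[
\ll\sum_{Y<\Nm\ee\le2N}\Big(\prod_{\pp|\ee}\frac C{q^2}\Big)\Big(\frac{\Nm\ee}NB^{2-1/100}+B\Big)\ll B^{1-1/200}+BY^{-1/2}.
\]
After this replacement we write $\dd=\dd_0(n)$, where $\dd_0$ is composed of the primes with $q\le Y$. There are $O_Y(1)$ choices of $\dd_0$, and we expand each $F_{\dd_0}$ in additive characters. The factors $X^*$ multiply to $(\Nm n)^{-3/2}$ in absolute value, and $\Nm n\asymp_YB$. The $n$ not prime to $x_1$ give zero. So Theorem \ref{thm3} bounds the new sum by $o(B)$ for each $Y$. Letting $Y\to\infty$ proves \eqref{goal}, and with it Proposition \ref{key}. \qed

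\section{Bilinear form computations}\label{bilinear}

We now prove Theorem \ref{thm3}. The set $S$ plays no role here. Define $\alpha$ by \eqref{basic} with $B=A$, and let
\[
\Sigma_n=(\Nm n)^{-1/2}\sum_{x,z}\alpha(x)\beta(z)K_n(x,z),\qquad K_n(x,z)=\overline\chi_n^{\,2}(x)\,\chi_n^3(x+z)\,\overline\chi_n(z).
\]
We must show that $\sum_n|\Sigma_n|=o(A^2)$.

Fix a real Schwartz function $W_0$ with compactly supported Fourier transform, such that $W(x)=W_0(x/\sqrt A)\ge1$ on discs containing the supports of $\alpha$ and $\beta$. Put $f_n=\alpha\overline\chi_n^{\,2}/W$. By Lemma \ref{flatlem}, for each $R$ the $f_n$ with $n\in\NN(R)$ and $\Nm n\le C_0A$ form a flat family.

\begin{Lem}\label{H}
Let $n$ be squarefree and prime to $6$, with $\Nm n\le C_0A$. The operator $H_n$ on $\ell^2(\OO)$ with kernel $(\Nm n)^{-1/2}W(x)W(z)\chi_n^3(x+z)$ satisfies
\[
\|H_nf\|_2\ll\frac A{\Nm n}\|f\|_2,\qquad\|H_nf\|_2\ll\Big(\frac A{\Nm n}\Big)^{1/2}\|\widehat f\|_\infty.
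\]
\end{Lem}

{\bf Proof:} Summing $Wf$ over residue classes is a map $\ell^2(\OO)\to\ell^2(\OO/n)$ of norm $\ll(A/\Nm n)^{1/2}$. By Gauss sums, the kernel $(\Nm n)^{-1/2}\chi_n^3(x+z)$ has norm at most $1$ on $\ell^2(\OO/n)$. This gives the first bound. Also $H_nf$ depends only on the values of $\widehat f$ within $O(A^{-1/2})$ of the points $h/n$. That set has measure $\ll\Nm n/A$, which gives the second bound. \qed

\bigskip

In particular $\Sigma_n\ll A$ for each of our moduli.

\subsection{Extracting two primes}

Fix $0<\epsilon<1$. The mean of $\sum_{\pp|n}q^{-1/2}$ is bounded, so we can choose $R$ such that at most $\epsilon A$ of our moduli lie outside $\NN(R)$. Choose $J\ge1$ as in \eqref{flat} for the corresponding family $f_n$. Let $Y$ be large and put $k=\lfloor Y^{1/2}\rfloor$. We take $A$ large in terms of all of these. Implied constants do not depend on $\epsilon,J,Y$ unless indicated.

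Divide the primes with $Y\le q\le\exp(Y^{1/4})$ into dyadic ranges. In each range form an even number of disjoint groups of $k$ primes, leaving out fewer than $2k$ primes. Put half of the groups of each range in a collection $\mathcal G_1$ and the other half in $\mathcal G_2$. The sum $\mathcal L_i$ of $1/q$ over the primes of $\mathcal G_i$ is $\asymp\log Y$. By the Tur\'an--Kubilius inequality, all but $O(A/\log Y)$ moduli have at least $\mathcal L_i/2$ prime factors from $\mathcal G_i$, for both $i$. Therefore
\[
\sum_n|\Sigma_n|\ll\Big(\epsilon+\frac1{\log Y}\Big)A^2+\frac1{\mathcal L_1\mathcal L_2}\sum_{\mathcal P_1\in\mathcal G_1,\,\mathcal P_2\in\mathcal G_2}\ \sum_{n'}\sum_m|\Sigma_{mn'}|.
\]
Here $m$ is the product of a prime in $\mathcal P_1$ and a prime in $\mathcal P_2$, and $mn'$ is one of our moduli in $\NN(R)$.

For a fixed pair of groups, all $\Nm m$ are $\asymp Q$ for some $Q$. There are $O(A/Q)$ choices of $n'$. The sum of $k^2/Q$ over all pairs of groups is $\ll\mathcal L_1\mathcal L_2$. So it is enough to prove, for each pair of groups and each $n'$, that
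\begin{equation}\label{groups}
\sum_m|\Sigma_{mn'}|\ll(\epsilon+JY^{-1/8})k^2A.
\end{equation}
Theorem \ref{thm3} then follows on letting $A\to\infty$, then $Y\to\infty$, and then $\epsilon\to0$.

Let $\mu_\pp\ll q^{-1/2}$ be the mean of $K_\pp$ over $\pp\nmid xz$, and put $K_\pp^0=K_\pp-\mu_\pp\one_{\pp\nmid xz}$. This has mean zero in each variable separately. The sum of a quadratic character over a quadratic polynomial with distinct roots is $O(1)$. Hence
\begin{equation}\label{corr}
\frac1q\sum_{z\bmod\pp}K_\pp^0(x,z)\overline{K_\pp^0(x',z)}\ll\one_{\pp|x-x'}+\frac1q,
\end{equation}
and the same holds with the two variables interchanged.

Let $\Sigma^0_{mn'}$ be $\Sigma_{mn'}$ with $K_m$ replaced by $K_m^0=\prod_{\pp|m}K_\pp^0$. The difference has one term for each $b|m$ with $b\ne1$. That term is $O(1/\Nm b)$ times the pairing of $H_{mn'/b}(f_{mn'/b}\one_{(x,b)=1})$ with a vector of norm $\ll\sqrt A$. The indicator has Wiener norm at most $4$. So \eqref{flat} and Lemma \ref{H} give
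\[
\Sigma_{mn'}-\Sigma^0_{mn'}\ll(JY^{-1/2}+\epsilon)A.
\]

Choose $c_m$ of modulus $1$ with $c_m\Sigma^0_{mn'}\ge0$, and put
\[
\mathcal K=\sum_mc_m(\Nm m)^{-1/2}K_m^0.
\]
This is periodic modulo the product $L$ of the primes of $\mathcal P_1\cup\mathcal P_2$ not dividing $n'$. Let $T$ be the operator whose kernel is $\mathcal K(x,z)$ times that of $H_{n'}$. The same expansion over $b|m$ and Lemma \ref{H} show that $\|T\|\ll k^2$. Write $f_{n'}=f^{(1)}+f^{(2)}$ as in \eqref{flat}. Then
\begin{equation}\label{toT}
\sum_m|\Sigma^0_{mn'}|\ll\sqrt A\,\|Tf_{n'}\|_2\ll\sqrt A\,\|Tf^{(1)}\|_2+\epsilon k^2A.
\end{equation}

\subsection{The trace estimate}

\begin{Lem}\label{trace}
For $r\ge1$, and $A$ large in terms of $r$ and $Y$, we have $\Tr(T^*T)^r\le(Crk^2)^rA$.
\end{Lem}

{\bf Proof:} By Gauss sums, up to a constant of modulus $1$,
\[
T=\sum_{h\bmod n'}\chi_{n'}^3(h)T_h,\qquad T_h(x,z)=\frac{W(x)W(z)\mathcal K(x,z)}{\Nm n'}\,e\Big(\frac{h(x+z)}{n'}\Big).
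\]
Each $T_h$ has rank and norm $O_Y(1)$. We first compare the character with random signs.

The trace $\Tr(T_{h_1}^*T_{h_2}\cdots T_{h_{2r-1}}^*T_{h_{2r}})$ is $O_{r,Y}(1)$, and it is unchanged when all $h_i$ are translated together. Since $W^2$ is band-limited and $\mathcal K$ is periodic, the trace vanishes unless
\[
\sqrt{-3}\,L\,(h_i-h_1)\equiv j_i\pmod{n'}\qquad\text{with }j_i=O_{r,Y}(1)\text{ for all }i.
\]
So only $O_{r,Y}(\Nm n')$ tuples contribute. Let $\varpi$ be a prime factor of $n'$ of largest norm. As $n'$ is squarefree, $\Nm\varpi\to\infty$ with $A$. Hence in a contributing tuple, two entries which agree modulo $\varpi$ have the same $j_i$, and so they agree modulo $n'$.

Group the tuples into orbits under translation by multiples of $n'/\varpi$. By Weil's bound, the mean of $\prod_i\chi_\varpi^3(h_i)$ over an orbit is $O(r(\Nm\varpi)^{-1/2})$, unless every entry occurs an even number of times. In that case it is $1+O(r/\Nm\varpi)$. Therefore
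\[
\Tr(T^*T)^r=\mathbb E\Tr(\widetilde T^*\widetilde T)^r+o(A),\qquad\widetilde T=\sum_h\pm\chi^3_{n'/\varpi}(h)T_h,
\]
with independent uniform signs. The noncommutative Khintchine inequality \cite{Bu} bounds the expectation by
\[
(2r)^r\max\Big(\Tr\big(\textstyle\sum_hT_h^*T_h\big)^r,\ \Tr\big(\sum_hT_hT_h^*\big)^r\Big).
\]

In the kernel of $\sum_hT_h^*T_h$, the sum over $h$ forces $x\equiv x'\,(n')$. By Poisson summation, the sum over $z$ is $O(A)$ times a complete average modulo $L$. Distinct $m$ are orthogonal in this average, because $K_\pp^0$ has mean zero in $z$. Using \eqref{corr} and $\Nm(mn')\asymp A$, the kernel is
\[
\ll|W(x)W(x')|\sum_m\sum_{b|m}\frac{\Nm b}{\Nm m}\one_{bn'|x-x'}.
\]
The sum of $|W|$ over a class modulo $bn'$ is $\ll\Nm m/\Nm b$. So the row sums, and hence the norm, are $O(k^2)$, and the trace is $O(k^2A)$. The same holds for $\sum_hT_hT_h^*$. \qed

\subsection{Proof of Theorem \ref{thm3}}

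Take $\ell=\lceil2kY^{1/4}\rceil$, so that $\Nm L\le e^\ell$. On the Fourier side, each $T_h$ takes a frequency $\theta$ to frequencies within $O(A^{-1/2})$ of $-\theta+\frac1{\sqrt{-3}L}\OO$. This set does not depend on $h$. Thus the Fourier kernel of $(T^*T)^\ell$ is supported on the pairs $(\theta,\theta')$ with $\theta-\theta'$ within $O(\ell A^{-1/2})$ of $\frac1{\sqrt{-3}L}\OO$. These pairs have measure $\ll\ell^2\Nm L/A$. By Cauchy--Schwarz and Lemma \ref{trace} with $r=2\ell$,
\[
\big\langle(T^*T)^\ell f^{(1)},f^{(1)}\big\rangle\ll J^2A\Big(\frac{\ell^2\Nm L}A\Big)^{1/2}\big(\Tr(T^*T)^{2\ell}\big)^{1/2}\le J^2(C\ell k^2)^\ell A.
\]
By the spectral theorem and H\"older's inequality, $\|Tf^{(1)}\|_2^{2\ell}$ is at most $\|f^{(1)}\|_2^{2\ell-2}$ times the left side. As $\|f^{(1)}\|_2\ll\sqrt A$, we get
\[
\|Tf^{(1)}\|_2\ll J\sqrt\ell\,k\sqrt A\ll JY^{-1/8}k^2\sqrt A.
\]
With \eqref{toT} this proves \eqref{groups}, and so Theorem \ref{thm3}. \qed

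\section{Appendix}

\subsection{Computing the local weights}

{\bf Proof of Lemma \ref{local1}:} We use three kinds of lattices in $\OO_\pp^2$:
\begin{itemize}
\item for $t'\in\PP^1(\FF_q)\setminus\{0,1,\infty\}$, the lattice of index $q$ defined by the line $t'$, with function $e_{t'}$;
\item for $j\ge1$, the lattice $y\equiv0\ (\pp^j)$, with function $e_j$;
\item for $j\ge1$ and $u\in\FF_q^\times$, the lattice $y\equiv u\pi^{2j}z\ (\pp^{2j+1})$, with function $e_{2j,u}$.
\end{itemize}
The lattice $\OO_\pp^2$ has the constant function $1$. Put $\vartheta=(1+\nu(X+X'))/(1-X'^2)$ and
\[
\mathcal Y=\sum_{j\ge1}q^j\Big[\Big(1+\frac\rho q\Big)e_{2j}-(X+X')e_{2j+1}+\sum_u\chi_\pp^3(u)e_{2j,u}\Big].
\]
We define the $c_\Lambda$ by
\begin{equation}\label{h}
h_\pp=1-\frac\rho q\sum_{t'}\lambda(t')g(t')+\sum_{t'}g(t')e_{t'}+\nu e_1+\frac\vartheta{1-X^2}\Big(\mathcal Y-\frac{(X+X')\rho}{1+\rho}e_1\Big).
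\end{equation}
All the coefficients are symmetric in $X,X'$ and have the stated size.

Note that $q^{-w}=X'/(qX)=\rho/U$. So $e_{t'}(t)$ equals $X$ if $t$ reduces to $t'$, and $X'/q$ otherwise. The first three terms of \eqref{h} therefore add up to
\[
b_0+\Big(X-\frac{X'}q\Big)g(t),\qquad b_0=1+\frac{X'}q\sum_{t'}\frac{\lambda(t')(1+\nu\lambda(t'))}{1-\lambda(t')X'}=1+O(|X'|).
\]

Let $r=v_\pp(y)$. Then $e_j=X^{\min(j,r)}(X'/q)^{\max(j-r,0)}$. The sum over $u$ vanishes unless $r=2j$. In that case $\lambda=\chi_\pp^3(y/\pi^rz)=\pm1$, and the sum is $(1-\rho/U)\lambda X^{2j+1}$. The rest of the bracket in $\mathcal Y$ equals $(1-X'^2/q)e_{2j}$ for $2j\ge r$, and these terms telescope. For $2j<r$ it equals $bX^{2j}$, where $b=1-X^2-\rho+\rho/q$. Hence $\mathcal Y=X'e_1$ for $r=0$, and
\[
\mathcal Y=b\sum_{j=1}^kU^j+\rho U^k\quad(r=2k+1),\qquad\mathcal Y=b\sum_{j=1}^{k-1}U^j+U^k\Big(1+\Big(1-\frac\rho U\Big)\lambda X\Big)\quad(r=2k\ge2).
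\]
We have the identities
\begin{gather*}
bU+\rho(U-1)=(U-\rho)(1-X^2),\qquad b+U-1=(U-\rho)(1-1/q),\\
(1+\lambda X)(1-\lambda X^*)=1-1/q+\lambda X(1-1/U)\qquad(\lambda=\pm1).
\end{gather*}
For $r\ge1$ we have $X'e_1=\rho$, and the identities give
\[
\mathcal Y-X'e_1=(1-X^2)\frac{U-\rho}{U-1}\Big(\frac{U^k}{\gamma_r}-1\Big).
\]
For $y=0$ the same formula holds without the term $U^k/\gamma_r$. Finally,
\[
X'-\frac{(X+X')\rho}{1+\rho}=\frac{X'(1-X^2)}{1+\rho}.
\]
So the formulas of the lemma hold with
\[
b_1=b_0+\Big(\nu+\frac{\vartheta X'}{1+\rho}\Big)\frac{X'}q,\qquad b_2=b_0+\Big(\nu+\frac{\vartheta X'}{1+\rho}\Big)X,\qquad b_3=\vartheta\,\frac{U-\rho}{U-1}.
\]

For the last assertion take $X'=X/q$ and $|X|\le q^{-1/2+\kappa}$. Apart from the constant $1$, only the lattices $t'$ contribute more than $O(q^{-5/4})$. They give
\[
\frac Xq\sum_{t'}\lambda(t')+\frac{X^2}q\sum_{t'}\lambda(t')^2+O(q^{-5/4}).
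\]
The first term is $-q^{-1-s}$ by Lemma \ref{mean}. The second sum is the Jacobi sum $\sum_t\chi_\pp^4(t)\chi_\pp^2(1-t)=-1$. \qed

\subsection{Computing the dual factors}

{\bf Proof of Lemma \ref{local2}:} The functional equation of $L(s,\psi_t)$ gives, for $\sigma=-5/4$ and $\re w=100$,
\[
L^S(\tfrac12+s,\psi_t)\prod_\pp P_\pp(t)=\prod_{v\in S}\gamma_v(t)\prod_\pp\gamma_\pp(t)h_\pp(t).
\]
Here $\gamma_\pp(t)=(1-\lambda X)/(1-\overline\lambda X^*)$ if $\eta_d$ is unramified at $\pp$, and $\gamma_\pp(t)=\eps_\pp(\eta_d)\sqrt qX$ otherwise.

Let $\vv$ be primitive at $\pp$. In the ramified case, $\eps_\pp(\eta_d)$ equals $\eps_\pp(\eta_x^2)\chi_\pp^4(z)$, $\eps_\pp(\eta_y^3)\chi_\pp^3(z)$ or $\eps_\pp(\eta_z)\chi_\pp^5(x)$, according as $\pp$ divides $x$, $y$ or $z$. With $m=v_\pp(xyz)$, the symbol $\langle z,x^4y^3\rangle_\pp$ equals $\chi_\pp^{4m}(z)$, $\chi_\pp^{3m}(z)$ or $\chi_\pp^{5m}(x)$ respectively. Thus the ratio $\gamma_\pp(t)/\WW_\pp(\vv)$ is:
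\begin{itemize}
\item $(1-\lambda X)/(1-\overline\lambda X^*)$, if $\pp\nmid xyz$;
\item $\gamma_rU^{-k}$, if $\pp|y$;
\item $1$, if $\pp|xz$ and $m=1$;
\item a character of $x$ or $z$, times $(\sqrt qX)^{1-m}$ or $(\sqrt qX)^{-m}(1-\lambda X)/(1-\overline\lambda X^*)$, if $\pp|xz$ and $m\ge2$.
\end{itemize}

Next let $\pp\nmid xz$, and replace $\vv$ by $\pi\vv$. The three root numbers in $\WW_\pp$ are multiplied by $\eps_\pp(\eta_\pi^2)\chi_\pp^2(x)$, $\eps_\pp(\eta_\pi^3)\langle y,\pi\rangle_\pp^3$ and $\eps_\pp(\eta_\pi)\chi_\pp(z)$. For the middle one, when $v_\pp(y)$ is odd, we use $\eps_\pp(\eta_\pi^3)^2=\langle\pi,-1\rangle_\pp^3$. The symbol is multiplied by $\langle\pi,\pi\rangle_\pp\langle\pi,y\rangle_\pp^3\chi_\pp(z)\chi_\pp^{-4}(x)$. So, by the choice of $\zeta_\pp$,
\begin{equation}\label{scale}
q^{-w}\WW_\pp(\pi\vv)=\nu X\chi_\pp^2(z/x)\WW_\pp(\vv).
\end{equation}
Define
\[
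\Psi_\pp(\vv)=\begin{cases}\gamma_\pp(t)h_\pp(t)-c_\pp\nu X\chi_\pp^2(z/x)\one_{\pp\nmid xz}\WW_\pp(\vv)&\text{if $\vv$ is primitive at }\pp,\\ c_\pp\WW_\pp(\vv)&\text{if }v_\pp(x)=v_\pp(z)=1,\\ 0&\text{otherwise.}\end{cases}
\]
By the list above and \eqref{scale}, $\Psi_\pp$ is invariant under scaling by $\OO_\pp^\times$, and $\sum_{i\ge0}q^{-iw}\Psi_\pp(\pi^i\vv)=\gamma_\pp(t)h_\pp(t)$ for primitive $\vv$. This gives \eqref{dualsum}, if we define $R_\pp$ by
\[
\Psi_\pp=\WW_\pp\,c_\pp(1+F_\pp)(\one_\pp+R_\pp).
\]
Then $R_\pp=0$ on all imprimitive vectors. The term $\nu$ was included in $h_\pp$ so that this could be arranged at a small cost on the primitive vectors. We check (i) and (ii) for these, case by case.

{\it Case $\pp\nmid xyz$.} Here $\chi_\pp^2(z/x)=\lambda^2$, so by \eqref{P}
\[
R_\pp=P_\pp-1-c_\pp\nu X\lambda^2(1-\overline\lambda X^*)\ll|\rho|+|X'|.
\]
This proves (i). For $\sigma\le-3/4$ we have $|X'|\le|\rho|\le q^{-2+\kappa}$. We expand in multiplicative characters of $x/z$. By Parseval, the coefficients have total size $\ll q^{-3/2+\kappa}$.

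{\it Case $\pp|y$.} Here $c_\pp(1+F_\pp)=1$ and $\chi_\pp^2(z/x)=1$, so
\[
R_\pp=(b_3-1-c_\pp\nu X)+(b_2-b_3)\gamma_rU^{-k}.
\]
This is bounded because $|U|\ge2$. For $r=1$ it equals $b_2-1-c_\pp\nu X\ll q^{-5/4}$. For $\sigma\le-3/4$ we have $|U|\ge q^{3/2}$, and both brackets are $O(q^{-3/2})$. For even $r$ we have $\gamma_r=\gamma'+\gamma''\chi_\pp^3(z)\chi_\pp^3(y/\pi^r)$, with constants $\gamma'\ll1$ and $\gamma''\ll|X|$. The functions $\one_{v_\pp(y)=r}$ and $\chi_\pp^3(y/\pi^r)\one_{v_\pp(y)=r}$ have Wiener norms at most $2$ and $\sqrt q$. Since $\sqrt q|X|=|U|^{1/2}$, the sum over $r$ converges. Expanding in additive characters of $x+z$, we get coefficients of total size $O(q^{-3/2})$.

{\it Case $\pp|xz$, $m=1$.} Here $R_\pp$ is the constant $b_1/c_\pp-1\ll q^{-1+\sigma}+|X'|$.

{\it Case $\pp|xz$, $m\ge2$.} Here $R_\pp=b_1\gamma_\pp/(c_\pp\WW_\pp)$. In the unramified case $\lambda$ is a function of $x$ times a function of $z$, and we expand in powers of $\lambda$. In either case the coefficients have total size $\ll q^{\sigma(m-1)}$. One variable is a multiple of $\pp^m$, and $\sum_{m\ge2}q^{\sigma(m-1)-m/2}\ll q^{-7/4}$ for $\sigma\le-3/4$.

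The holomorphy and the periodicity can be read off from these formulas. \qed

\end{document}
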